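\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ass}{Assumptions}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}\newcommand{\FF}{\mathbb F}\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\tT}{\widetilde T}\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}\newcommand{\cl}{\mathrm{cl}}
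\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\spec}{spec}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Extended states for the Anderson model\\ on Cayley graphs of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Anderson model with a bounded i.i.d.\ potential on graphs that resemble a tree only at large distances. On every Cayley graph of a non-abelian free group, we prove that a compact interval of the unperturbed spectrum avoiding a fixed finite set carries purely absolutely continuous spectrum at weak disorder. Every Cayley graph of a non-elementary virtually free group has an interval with this property. On Bethe strips we cover the union of the bands, apart from the band edges, whereas the theorem of Klein and Sadel covers their intersection. The proof combines a nilpotent linearization with a stability analysis of its Dyson equation in the presence of closed channels.
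\end{abstract}

\section{Introduction}

The Anderson model $H_\lambda=A+\lambda V$ describes a quantum particle on a graph with adjacency operator $A$, subject to an i.i.d.\ potential $V$. The problem of \emph{extended states} asks whether the absolutely continuous spectrum of $A$ survives for small $\lambda$. On the regular tree the Green function obeys a closed recursion \cite{AAT}, and Klein \cite{Kl} gave a positive answer: every compact interval inside the spectrum carries purely absolutely continuous spectrum at weak disorder.

Other approaches to the tree were found by Aizenman, Sims and Warzel \cite{ASW} and by Froese, Hasler and Spitzer \cite{FHS}, and a second mechanism of delocalization, based on resonances, was discovered in \cite{AW}. Klein's theorem was extended to trees of finite cone type in \cite{KLW}; see \cite{AB} for random trees. Among graphs with cycles, the best understood are the \emph{Bethe strips}, i.e., products of a tree with a finite graph \cite{FHH,KS,Sa}. Their unperturbed spectrum is a union of shifted bands. Klein and Sadel \cite{KS} proved pure absolute continuity in the \emph{intersection} of these bands, which may be empty. Shamis \cite{Sh} extended the resonance criterion of \cite{AW} to strips with potentials such as GOE matrices.

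These theorems rely on the exact local geometry of the graph, while delocalization is expected to be caused by its growth at large distances. The first test is to change the generating set of the free group. The new Cayley graph is still quasi-isometric to a tree, but it has cycles and in general no product structure. To our knowledge, the existence of extended states on such graphs has remained open.

We settle this problem for all generating sets, at all but finitely many energies of the unperturbed spectrum. We also obtain extended states on every Cayley graph of a non-elementary virtually free group, and we pass from the intersection to the union of the bands on Bethe strips. The single-site distribution is an arbitrary law with bounded support, for instance a Bernoulli law.

There are two obstacles. First, cycles destroy the recursion. We restore it by the method that Erd\H os, Kr\"uger and Nemish \cite{EKN} developed for polynomials of Wigner matrices, building on the linearization trick of \cite{HT}. The operator $A$ is a polynomial in the shifts of the tree. We replace it by a nearest neighbour operator $L$ with matrix coefficients, whose \emph{generalized resolvent} $(L+\lambda V-zJ)^{-1}$ contains the resolvent of $H_\lambda$ as a corner. Here $J$ is a projection, so the usual resolvent bound is lost. As in \cite{EKN}, nilpotency recovers it, and in our setting it does so on every branch of the tree. At $\lambda=0$ the recursion becomes a Dyson equation, whose stability we have to prove. This equation is regular off a finite set because its solution is algebraic, a phenomenon going back to Aomoto \cite{Ao} and Lalley \cite{La}. For polynomials of Wigner matrices, stability off a finite set of energies was recently used in \cite{GHW}.

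The second obstacle is that the imaginary part of the solution may have a kernel. The directions in this kernel are \emph{closed channels}: they decay and carry no current. They are produced by the linearization, and they are also present on a strip at any energy outside one of the bands. The solution then lies on the boundary of the matrix upper half-plane, where the hyperbolic distance to it, used in \cite{FHS,FHH,KLW}, is infinite. Moreover, the recursion averages only boundedly many terms, so the concentration available in \cite{EKN} is absent. Our main new tool is a deterministic $\ell^2$ estimate with a weight adapted to the disorder. The weight increases only below vertices with \emph{two} atypical descendants. Such vertices are quadratically rare, which lets us close a bootstrap for the second moment of the Green function.

Section~\ref{sec:main} states the results. Section~\ref{sec:lin} constructs the linearization and Section~\ref{sec:DEL} analyses the Dyson equation. Section~\ref{sec:proof} proves stability under three conditions on its solution, and Section~\ref{sec:ex} verifies these conditions for the graphs above.

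\section{Main results}\label{sec:main}

\subsection{Linearization and Dyson equation}

Let $\GG$ be a free product of finitely many copies of $\ZZ$ and $\ZZ_2$, with standard symmetric generating set $S$, $|S|\ge3$. We identify its elements with reduced words, the vertices of the $|S|$-regular tree. The \emph{type} $t(v)$ of a word $v\ne e$ is its last letter, and $t(e):=\circ$. For a type $a$ and a reduced word $w$ we write $a\to w$ if $w$ does not begin with $a^{-1}$; this is no restriction if $a=\circ$. The \emph{branch} at $v$ is $\TT_v:=\{vw:t(v)\to w\}$. Sums over $b$ or $w$ at a vertex of type $a$ run over letters with $a\to b$ or words with $a\to w$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for operator and $\ell^2$ norms. Scalar products are linear in the second variable.

On $\ell^2(\GG;\CC^q)$ we consider a periodic operator of finite range,
\begin{equation}\label{eq:H0}
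(H_0\varphi)(v)=\sum_{|h|\le d}P_h\,\varphi(vh),\qquad P_{h^{-1}}=P_h^*\in\CC^{q\times q}.
\end{equation}

\begin{defn}[Nilpotent linearization]
Let $m\ge q$, and let
\[
(L\psi)(v)=K_0\psi(v)+\sum_{a\in S}K_a\psi(va),\qquad K_0=K_0^*,\quad K_{a^{-1}}=K_a^*,
\]
act on $\ell^2(\GG;\CC^m)$. We call $L$ a \emph{nilpotent linearization} of $H_0$ if, with respect to $\CC^m=\CC^q\oplus\CC^{m-q}$,
\[
L=\begin{pmatrix}L_{11}&L_{12}\\L_{21}&\widehat L\end{pmatrix},\qquad
\widehat L=\begin{pmatrix}0&\cN^*-1\\ \cN-1&0\end{pmatrix},\qquad
H_0=L_{11}-L_{12}\widehat L^{-1}L_{21},
\]
where $\cN$ is strictly triangular in the internal index. If $d=1$ we allow $m=q$ and $L=H_0$. We denote by $J$ the orthogonal projection onto $\CC^q$.
\end{defn}

Let $L_\TT$ be the compression of $L$ to a subset $\TT\subset\GG$.

\begin{lem}[A priori bound]\label{lem:apriori}
Every $H_0$ of the form \eqref{eq:H0} has a nilpotent linearization. For any such $L$ there is a constant $C$ with the following property. If $\TT\subset\GG$, $z\in\CC_+$ and $U=JUJ$ is bounded and self-adjoint on $\ell^2(\TT;\CC^m)$, then $L_\TT+U-zJ$ is invertible, and $\psi=(L_\TT+U-zJ)^{-1}f$ satisfies
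\begin{equation}\label{eq:apriori}
\|\psi\|\le C\Big(1+\frac1{\Im z}\Big)\|f\|,\qquad \|\psi\|\le C\big(\|J\psi\|+\|f\|\big).
\end{equation}
\end{lem}

Fix a nilpotent linearization. The $(v,v)$ block of $(L_{\TT_v}-zJ)^{-1}$ depends only on $a=t(v)$; we call it $M_a(z)$. By the Schur complement formula, these matrices are invertible and solve the \emph{Dyson equation for the linearization}
\begin{equation}\label{eq:DEL}
M_a^{-1}=K_0-zJ-\sum_{b:\,a\to b}K_bM_bK_b^*,\qquad a\in S\cup\{\circ\}.
\end{equation}
Its \emph{stability operator} acts on families $R=(R_a)$ of $m\times m$ matrices by
\[
\cL:=1-\cK,\qquad \cK[R]_a:=\sum_{b:\,a\to b}M_aK_bR_bK_b^*M_a .
\]
We also need the \emph{transfer matrices}
\[
T_b:=-M_bK_b^*,\quad \tT_b:=-M_b^*K_b^*,\qquad T_w:=T_{w_n}\cdots T_{w_1},\quad \tT_w:=\tT_{w_n}\cdots\tT_{w_1},
\]
where $w=w_1\cdots w_n$ is reduced.

\begin{ass} At a real energy $E$ we consider three conditions.
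\begin{itemize}
\item[(\textbf{M1})] All $M_a$ extend analytically to a neighbourhood of $E$.
\item[(\textbf{M2})] $\cL(E)$ is invertible.
\item[(\textbf{M3})] $\max_{|w|=n}\|\tT_w(E)\|\to0$ as $n\to\infty$.
\end{itemize}
\end{ass}

The first two are the analogues of the conditions with the same names in \cite{EKN}. The third says that a wave cannot keep its current on a single ray of the tree. Under (\textbf{M1}) the density of states is $\rho(E):=(\pi q)^{-1}\Im\Tr JM_\circ(E)$.

\begin{lem}[Regular energies]\label{lem:regular}
There is a finite set $\Sigma_0\subset\RR$ such that \textup{(\textbf{M1})} and \textup{(\textbf{M2})} hold at every $E\notin\Sigma_0$, and $\rho>0$ on $\spec H_0\setminus\Sigma_0$.
\end{lem}

\subsection{Random operators}

Let $V=\bigoplus_{v\in\GG}V_v$, where the $V_v$ are i.i.d.\ Hermitian $q\times q$ matrices with $\|V_v\|\le1$, and put $H_\lambda:=H_0+\lambda V$. We extend $V_v$ by zero to $\CC^m$. Let $Z_v(z)$ be the $(v,v)$ block of $(L_{\TT_v}+\lambda V-zJ)^{-1}$. Then
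\begin{equation}\label{eq:rec}
Z_v^{-1}=K_0-zJ+\lambda V_v-\sum_bK_bZ_{vb}K_b^*,
\end{equation}
and $G_\lambda(z):=JZ_e(z)J$ is the $(e,e)$ block of $(H_\lambda-z)^{-1}$. The law of $Z_v$ depends only on $t(v)$, and matrices belonging to disjoint branches are independent.

\begin{thm}[Stability of the Dyson equation]\label{thm:stab}
Assume \textup{(\textbf{M1})--(\textbf{M3})} at $E\in\RR$. There are $\kappa_0,C>0$, depending only on $L$ and $E$, such that
\[
\EE\,\|Z_v(z)-M_{t(v)}(E)\|^2\le C\big(|\lambda|+|z-E|\big)^2
\]
for all $v\in\GG$, $\lambda\in\RR$ and $z\in\CC_+$ with $|\lambda|+|z-E|\le\kappa_0$.
\end{thm}

\begin{defn}[Extended states]
A non-degenerate compact interval $I$ \emph{carries extended states} if there is $\lambda_0>0$, independent of the law of the potential, such that for each $|\lambda|\le\lambda_0$ almost surely $I\subset\spec H_\lambda$ and the spectrum of $H_\lambda$ is purely absolutely continuous in $I$.
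\end{defn}

\begin{cor}\label{cor:ext}
If \textup{(\textbf{M1})--(\textbf{M3})} and $\rho(E)>0$ hold at every $E\in I$, then $I$ carries extended states.
\end{cor}

Our main theorem has no assumptions on the Dyson equation. In (i) and (ii), $\Lambda$ is any finite symmetric generating set of a group $\Gamma$, the operator $(A\varphi)(\gamma)=\sum_{s\in\Lambda}\varphi(\gamma s)$ acts on $\ell^2(\Gamma)$, and $H_\lambda=A+\lambda V$ with an i.i.d.\ potential taking values in $[-1,1]$.

\begin{thm}[Extended states]\label{thm:main}\
\begin{itemize}
\item[(i)] Let $\Gamma$ be free of rank at least two. There is a finite set $\Sigma$ such that every compact interval in $\spec A\setminus\Sigma$ carries extended states.
\item[(ii)] Let $\Gamma$ have a free subgroup of finite index and rank at least two. There is $\delta>0$ such that every compact interval in $(\|A\|-\delta,\|A\|)$ carries extended states.
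\item[(iii)] Let $A$ be the adjacency operator of the $(\nu+1)$-regular tree, $\nu\ge2$, and let $B$ be a Hermitian $q\times q$ matrix with eigenvalues $\beta_1,\dots,\beta_q$. For $H_0=A\otimes1+1\otimes B$, every compact interval in $\bigcup_i(\beta_i-2\sqrt\nu,\beta_i+2\sqrt\nu)$ that contains none of the points $\beta_i\pm2\sqrt\nu$ carries extended states.
\end{itemize}
\end{thm}

\begin{rem}
Unlike \cite{Kl,KS}, we do not treat unbounded potentials. For groups with torsion we make no claim about the whole spectrum, because (\textbf{M3}) can fail on intervals. For example, on $\FF_2\times\ZZ_2$ with generators $(a_1^{\pm1},0)$, $(a_2^{\pm1},0)$, $(a_2^{\pm1},1)$, the operator $A$ acts on $\ZZ_2$-odd functions as a direct sum of adjacency operators of $\ZZ$.
\end{rem}

\section{Linearization: nilpotency and a priori bound}\label{sec:lin}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
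Introduce auxiliary functions $\chi_h\in\ell^2(\GG;\CC^q)$ for $1\le|h|\le d$. For $a\in S$ and reduced words $ah$ with $h\neq e$, define
\[
(\mathcal B\varphi)_a(v):=\varphi(va),\qquad (\cN\chi)_{ah}(v):=\chi_h(va),\qquad (\mathcal Q\chi)(v):=\frac12\sum_{h\ne e}P_h\chi_h(v).
\]
All other components of $\mathcal B\varphi$ and $\cN\chi$ are zero. The operator $\cN$ is strictly triangular in the index $h$, and induction on $|h|$ gives $((1-\cN)^{-1}\mathcal B\varphi)_h(v)=\varphi(vh)$. Hence $\mathcal Q(1-\cN)^{-1}\mathcal B=\frac12(H_0-P_e)$, and
\[
L:=\begin{pmatrix}P_e&\mathcal Q&\mathcal B^*\\ \mathcal Q^*&0&\cN^*-1\\ \mathcal B&\cN-1&0\end{pmatrix}
\]
is a nilpotent linearization of $H_0$.

For any nilpotent linearization, the compression $\cN_\TT$ is still strictly triangular. Therefore $(1-\cN_\TT)^{-1}$ is a finite geometric series and $\|\widehat L_\TT^{-1}\|\le C$ uniformly in $\TT$. The Schur complement of $\widehat L_\TT$ in $L_\TT+U-zJ$ is a self-adjoint operator minus $z$. This proves invertibility and the first bound. The lower block row of the equation reads
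\[
(1-J)\psi=\widehat L_\TT^{-1}\big((1-J)f-(L_{21})_\TT J\psi\big),
\]
which gives the second.
\end{proof}

Fix a vertex $o$, a vector $f\in\CC^m$ and $z\in\CC_+$, and put $\eta=\Im z$. We will repeatedly use the solution
\begin{equation}\label{eq:psi}
\psi:=(L_{\TT_o}+\lambda V-zJ)^{-1}\delta_of,\qquad\text{for which}\qquad \psi_o=Z_of,\quad \psi_{vb}=-Z_{vb}K_b^*\psi_v .
\end{equation}
Its restriction to $\TT_v$ solves the equation on $\TT_v$ with source $\delta_vZ_v^{-1}\psi_v$. Pairing this equation with $\psi$ and taking imaginary parts gives the formula for the \emph{current} through $v$:
\begin{equation}\label{eq:current}
\cJ_v:=-\Im\la\psi_v,Z_v^{-1}\psi_v\ra=\eta\sum_{u\in\TT_v}|J\psi_u|^2 .
\end{equation}

\section{Solution to the Dyson equation}\label{sec:DEL}

Iterating $\cK$ gives $\cK^n[R]_a=\sum_{|w|=n}\cK_{a,w}[R_{w_n}]$, where
\begin{equation}\label{eq:Kw}
\cK_{a,w}[R]:=M_a\tT_{w'}^*K_{w_n}RK_{w_n}^*T_{w'}M_a,\qquad w':=w_1\cdots w_{n-1}.
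\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
For $z\in\CC_+$, the $(w,e)$ and $(e,w)$ blocks of $(L-zJ)^{-1}$ are $T_wM_\circ$ and $M_\circ\tT_w^*$. Hence $\|T_w\|$ and $\|\tT_w\|$ are square summable. By \eqref{eq:Kw} the Neumann series of $\cL(z)^{-1}$ converges.

Multiplied by $M_a$ from the left, \eqref{eq:DEL} is a polynomial system in $(z,M)$. Its derivative in $M$ is $\cL$, up to invertible factors. By the implicit function theorem, the solution set coincides near $(z,M(z))$ with the graph of $M$. This graph thus lies on an algebraic curve, and the entries of $M$ are branches of algebraic functions. They continue analytically across all but finitely many real points. The algebraic function $\det\cL(z)$ is not identically zero, so it has finitely many zeros.

On each of the finitely many intervals of analyticity, $\rho$ is algebraic. Either it has finitely many zeros there, or it vanishes identically and the interval is disjoint from $\spec H_0$.
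\end{proof}

For the rest of this section, assume (\textbf{M1}) and evaluate all matrices at $E$. Equation \eqref{eq:DEL} persists at $E$, so $M_a$ is invertible. Put
\[
Y_a:=-\Im M_a^{-1}=\sum_bK_b(\Im M_b)K_b^*\ge0,\qquad \cC_a:=\ker Y_a .
\]
We call $\cC_a$ the space of \emph{closed channels}. At a vertex of type $a$ we decompose vectors as $x=x^\op+x^\cl$, with $x^\cl\in\cC_a$ and $x^\op\perp\cC_a$. Since $\Im M_b=M_b^*Y_bM_b=M_bY_bM_b^*$, we have
\begin{equation}\label{eq:iso}
Y_a=\sum_bT_b^*Y_bT_b=\sum_b\tT_b^*Y_b\tT_b .
\end{equation}
If $x\in\cC_a$ and $a\to b$, then $(\Im M_b)K_b^*x=0$, and hence $T_bx=\tT_bx\in\cC_b$.

\begin{lem}[Open and closed channels]\label{lem:channels}
There are $C>0$ and $r\in(0,1)$ such that, for all types $a$ and all $n$,
\begin{align}
\sum_{|w|=n,\ a\to w}|T_wx|^2&\le Cr^n|x|^2\qquad(x\in\cC_a),\label{eq:closed}\\
\sum_{|w|=n}\big(\|T_w\|^2+\|\tT_w\|^2\big)&\le C.\label{eq:power}
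\end{align}
Moreover, \textup{(\textbf{M3})} holds if $\max_{|w|=n,\,a\to w}|(\tT_wx)^\op|\to0$ for all $a\in S$ and $x\in\CC^m$.
\end{lem}

\begin{proof}
Let $x\in\cC_a$. Use \eqref{eq:psi} with $t(o)=a$, $\lambda=0$, $z=E+i\eta$ and $f=M_a(z)^{-1}x$, so that $\psi_{ow}=T_w(z)x$. By \eqref{eq:current} and analyticity,
\[
\eta\|J\psi\|^2=-\Im\la x,M_a(z)^{-1}x\ra=\la x,Y_ax\ra+O(\eta)=O(\eta).
\]
The second bound in \eqref{eq:apriori} shows that $\|\psi\|$ stays bounded as $\eta\downarrow0$. By Fatou's lemma, $\sum_w|T_wx|^2<\infty$. The spaces $\cC_a$ have finite dimension, so there is an $n$ for which the left side of \eqref{eq:closed} is at most $\frac12|x|^2$ for all $a$ and $x\in\cC_a$. The invariance of the closed channels allows us to iterate, which proves \eqref{eq:closed}.

For general $x$ put $x_i:=T_{w_1\cdots w_i}x$. The same invariance gives
\begin{equation}\label{eq:duhamel}
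x_n=x_n^\op+T_wx^\cl+\sum_{i=1}^nT_{w_{i+1}\cdots w_n}\big(T_{w_i}x_{i-1}^\op\big)^\cl .
\end{equation}
By \eqref{eq:iso}, the sum of $|x_i^\op|^2$ over all words of length $i$ is at most $C|x|^2$. By \eqref{eq:closed}, the $i$-th term in the last sum therefore has $\ell^2$ norm at most $Cr^{(n-i)/2}|x|$ as a function of $w$. This proves \eqref{eq:power} for $T$, and the same argument applies to $\tT$. Taking the maximum over $w$ in \eqref{eq:duhamel} for $\tT$ proves the last statement.
\end{proof}

\section{Proof of the stability theorem}\label{sec:proof}

Fix $E$ satisfying (\textbf{M1})--(\textbf{M3}). Throughout, $M_a,T_w,\tT_w,\cK$ are evaluated at $E$, while $Z_v$ is evaluated at $z\in\CC_+$. Put
\[
\kappa:=|\lambda|+|z-E|,\qquad D_v:=\lambda V_v-(z-E)J,\qquad \Delta_v:=Z_v-M_{t(v)} .
\]
Then $\|D_v\|\le\kappa$. Subtracting \eqref{eq:rec} from \eqref{eq:DEL} gives
\begin{equation}\label{eq:W}
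W_v:=M_{t(v)}^{-1}-Z_v^{-1}=-D_v+\sum_bK_b\Delta_{vb}K_b^* .
\end{equation}
By (\textbf{M3}) and submultiplicativity, we can increase $r<1$ so that also
\begin{equation}\label{eq:single}
\max_{|w|=n}\|\tT_w\|^2\le Cr^n .
\end{equation}
Fix $\theta>1$ with $\theta r<1$. We use two more parameters, a large integer $k$ and a small $\eps>0$. Constants $C$ depend only on $L$ and $E$, and constants $C_k$ may also depend on $k$. None of them depends on $\eps$, $\lambda$ or $z$.

\subsection{A weighted estimate}

A vertex $v$ is \emph{bad} if $\|\Delta_v\|>\eps$. It is \emph{exceptional} if at least two of its descendants at distance exactly $k$ are bad. For small $\eps$, every vertex that is not bad satisfies $\|W_v\|\le C\eps$.

Fix a root $o$. The \emph{skeleton} consists of the vertices of $\TT_o$ whose distance from $o$ is a multiple of $k$. Define a weight on $\TT_o$ by $\omega_o:=1$ and, for $v$ in the skeleton and $1\le|w|\le k$,
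\[
\omega_{vw}:=\begin{cases}\theta^{|w|}\,\omega_v&\text{if $v$ is exceptional,}\\ \theta^{-|w|}\,\omega_v&\text{otherwise.}\end{cases}
\]
Let
\[
\Omega_o:=\sup_{u\in\TT_o}\ \sum_{v\in[o,u]}\omega_v\ \in[1,\infty],
\]
where $[o,u]$ is the path from $o$ to $u$.

\begin{lem}[Deterministic bound]\label{lem:det}
There are $k$, $\eps_0$ and $C$ such that, for $\kappa\le\eps\le\eps_0$ and every realization of the potential,
\[
\|\Delta_o\|\le C\eps\,\Omega_o .
\]
\end{lem}

\begin{proof}
We may assume $\Omega_o<\infty$. Let $\psi$ be given by \eqref{eq:psi} and put $\xi_v:=W_v\psi_v$. Write $\|\psi\|_\omega^2:=\sum_v\omega_v|\psi_v|^2$. The weight is bounded, and so is $W_v$ for fixed $z$. Thus $\|\psi\|_\omega$ and $\|\xi\|_\omega$ are finite. From \eqref{eq:psi}, \eqref{eq:W} and \eqref{eq:current} we obtain
\begin{align}
\psi_o&=M_{t(o)}(f+\xi_o),\qquad \psi_{vb}=T_b\psi_v+M_b\xi_{vb},\label{eq:F}\\
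\xi_v&=-D_v\psi_v+\sum_b\tT_b^*\xi_{vb},\label{eq:B}\\
\cJ_v&=\la\psi_v,Y_{t(v)}\psi_v\ra+\Im\la\psi_v,\xi_v\ra .\label{eq:J}
\end{align}
For \eqref{eq:B} we used that $\Delta_{vb}K_b^*\psi_v=-\psi_{vb}+T_b\psi_v=-M_b\xi_{vb}$.

\medskip\noindent\emph{Step 1: $\psi$ is controlled by $\xi$ and the source.}
By \eqref{eq:current},
\[
\sum_v\omega_v\cJ_v=\eta\sum_u|J\psi_u|^2\sum_{v\in[o,u]}\omega_v\le\Omega_o\,\cJ_o\le\Omega_o\,|f|\,\|\psi\|_\omega .
\]
Each $Y_a$ is positive definite on $\cC_a^\perp$, so \eqref{eq:J} gives
\begin{equation}\label{eq:open}
\|\psi^\op\|_\omega^2\le C\big(\Omega_o|f|+\|\xi\|_\omega\big)\|\psi\|_\omega .
\end{equation}
For the closed part, \eqref{eq:F} gives $\psi_{vb}^\cl=T_b\psi_v^\cl+h_{vb}$, where $h_{vb}:=(T_b\psi_v^\op+M_b\xi_{vb})^\cl$. With $h_o:=\psi_o^\cl$, it follows that $\psi^\cl=\sum_{n\ge0}h^{(n)}$. Here $h^{(n)}_{vw}:=T_wh_v$ for $|w|=n$, and $h^{(n)}$ vanishes at distance less than $n$ from $o$. Since $\omega_{vw}\le\theta^{|w|}\omega_v$, the bound \eqref{eq:closed} implies $\|h^{(n)}\|_\omega^2\le C(\theta r)^n\|h\|_\omega^2$. Hence
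\[
\|\psi^\cl\|_\omega\le C\|h\|_\omega\le C\big(|f|+\|\psi^\op\|_\omega+\|\xi\|_\omega\big).
\]
Together with \eqref{eq:open}, this yields
\begin{equation}\label{eq:step1}
\|\psi\|_\omega\le C\big(\Omega_o|f|+\|\xi\|_\omega\big).
\end{equation}

\noindent\emph{Step 2: $\xi$ is small compared with $\psi$.}
Iterating \eqref{eq:B} gives, for every $n\geq1$,
\begin{equation}\label{eq:Bn}
\xi_v=\sum_{|w|=n}\tT_w^*\xi_{vw}-\sum_{|w|<n}\tT_w^*D_{vw}\psi_{vw}.
\end{equation}
Let $v$ be in the skeleton and take $n=k$. The squared norm of the second sum is at most $C_k\eps^2\sum_{|w|<k}|\psi_{vw}|^2$. For the first sum we distinguish two cases.

If $v$ is exceptional, then Cauchy--Schwarz and \eqref{eq:power} give
\[
\omega_v\Big|\sum_{|w|=k}\tT_w^*\xi_{vw}\Big|^2\le C\theta^{-k}\sum_{|w|=k}\omega_{vw}|\xi_{vw}|^2 .
\]
If $v$ is not exceptional, at most one of the vertices $vw$ is bad. We use \eqref{eq:single} for this vertex and $|\xi_{vw}|\le C\eps|\psi_{vw}|$ for all the others, and find
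\[
\omega_v\Big|\sum_{|w|=k}\tT_w^*\xi_{vw}\Big|^2\le C(\theta r)^k\sum_{|w|=k}\omega_{vw}|\xi_{vw}|^2+C_k\eps^2\sum_{|w|=k}\omega_{vw}|\psi_{vw}|^2 .
\]
We now fix $k$ so large that $C\theta^{-k}\le\frac14$ and $C(\theta r)^k\le\frac14$ in these two estimates. In both cases,
\[
\omega_v|\xi_v|^2\le\frac12\sum_{|w|=k}\omega_{vw}|\xi_{vw}|^2+C_k\eps^2\sum_{|w|\le k}\omega_{vw}|\psi_{vw}|^2 .
\]
Sum over the skeleton and absorb the first term. The skeleton then contributes at most $C_k\eps^2\|\psi\|_\omega^2$ to $\|\xi\|_\omega^2$. For any other vertex, use \eqref{eq:Bn} with the $n<k$ that reaches the next level of the skeleton. Altogether,
\begin{equation}\label{eq:step2}
\|\xi\|_\omega\le C_k\,\eps\,\|\psi\|_\omega .
\end{equation}

For small $\eps$, \eqref{eq:step1} and \eqref{eq:step2} imply $\|\psi\|_\omega\le C\Omega_o|f|$, and then $|\xi_o|\le C_k\eps\Omega_o|f|$. By \eqref{eq:F}, $\Delta_of=M_{t(o)}\xi_o$, and the lemma follows.
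\end{proof}

From now on $k$ is fixed, and $C$ may depend on it.

\subsection{Exceptional vertices are rare}

Let $p:=\max_v\PP(v\text{ is bad})$. This is a maximum over finitely many types.

\begin{lem}\label{lem:rare}
There are $p_0,C>0$ such that the following holds if $p\le p_0$. For each $o$ there is a random variable $\Theta_o\ge0$ with
\[
\Omega_o\le C(1+\Theta_o),\qquad \PP(\Theta_o\ne0)\le\EE\,\Theta_o^2\le Cp^2 .
\]
\end{lem}

\begin{proof}
Consider chains $o=v_0,v_1,\dots,v_{n-1}$ of consecutive skeleton vertices. Let $j_n$ be the largest number of exceptional vertices in such a chain, with $j_0:=0$. At distance between $nk$ and $(n+1)k$ from $o$, the weight is at most $\theta^k\theta^{k(2j_n-n)}$. Therefore $\Omega_o\le C(1+\Theta_o)$ with
\[
\Theta_o:=\sum_{n\ge1}\theta^{kn}\,\mathbf 1(j_n>n/4).
\]

Suppose that a chain contains $j\ge1$ exceptional vertices. For the last of them, select two bad descendants at distance $k$. For each earlier one $v_i$, select a bad descendant at distance $k$ that differs from $v_{i+1}$. The $j+1$ selected vertices have pairwise disjoint branches, so the events that they are bad are independent.

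Put $Q:=|S|^k$. There are at most $Q^n$ chains, $2^n$ choices of positions and $Q^{j+1}$ choices of the selected vertices. Hence $\PP(j_n\ge j)\le(2Q)^n(Qp)^{j+1}$. With $j=\lfloor n/4\rfloor+1$, Minkowski's inequality gives
\[
(\EE\,\Theta_o^2)^{1/2}\le\sum_{n\ge1}\theta^{kn}(2Q)^{n/2}(Qp)^{1+\frac12\lfloor n/4\rfloor}\le Cp
\]
for small $p$. Finally, $\Theta_o\ge1$ whenever $\Theta_o\ne0$.
\end{proof}

\subsection{Bootstrap}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $\Phi:=\max_v\EE\|\Delta_v\|_{\mathrm{HS}}^2$, which is finite by Lemma~\ref{lem:apriori}. We claim that there are $\eps>0$ and $C_*$ such that
\begin{equation}\label{eq:boot}
\kappa\le\eps\quad\text{and}\quad\Phi\le\eps^4\qquad\Longrightarrow\qquad\Phi\le C_*\kappa^2 .
\end{equation}
Under the hypotheses, $p\le\Phi/\eps^2\le\eps^2$. For small $\eps$, Lemmas~\ref{lem:det} and~\ref{lem:rare} therefore give
\begin{equation}\label{eq:tail}
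\|\Delta_v\|\le C\eps(1+\Theta_v),\qquad \PP(\Theta_v\ne0)\le\EE\,\Theta_v^2\le Cp^2 .
\end{equation}

Define the error in the linearized recursion at a vertex $v$ of type $a$ by
\begin{equation}\label{eq:R}
R_v:=\Delta_v-\sum_bM_aK_b\Delta_{vb}K_b^*M_a .
\end{equation}
Suppose first that $\Theta_{vb}=0$ for all children of $v$. Then $\|W_v\|\le C\eps$ by \eqref{eq:W}, and
\[
\Delta_v=(M_a^{-1}-W_v)^{-1}-M_a=M_aW_vM_a+O(\|W_v\|^2).
\]
Thus $\|R_v\|\le C(\kappa+\eps\sum_b\|\Delta_{vb}\|)$ on this event. Its complement has probability at most $Cp^2$, and there we use $\|R_v\|\le C\eps(1+\Theta_v+\sum_b\Theta_{vb})$. Since $\eps^2p^2\le\eps^2\Phi$, we obtain
\begin{equation}\label{eq:Rbound}
\mathcal E:=\max_v\EE\|R_v\|_{\mathrm{HS}}^2\le C\big(\kappa^2+\eps^2\Phi+\eps^2p^2\big)\le C\big(\kappa^2+\eps^2\Phi\big).
\end{equation}

Taking expectations in \eqref{eq:R} gives $\cL[\EE\Delta]=\EE R$. By (\textbf{M2}), $\|\EE\Delta_v\|\le C\mathcal E^{1/2}$. To control the fluctuations, iterate \eqref{eq:R}:
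\[
\Delta_v=\sum_{|w|=n}\cK_{a,w}[\Delta_{vw}]+R_v+\sum_{0<|w|<n}\cK_{a,w}[R_{vw}].
\]
The terms of the first sum are independent. By \eqref{eq:Kw}, \eqref{eq:power} and \eqref{eq:single}, its variance in the Hilbert--Schmidt norm is at most
\[
C\Phi\sum_{|w|=n-1}\|\tT_w\|^2\|T_w\|^2\le Cr^n\Phi .
\]
Fix $n$, independently of $\eps$, so that this is at most $\Phi/4$. The mean of the first sum and all remaining terms are $O(\mathcal E^{1/2})$ in $L^2$. Hence $\Phi^{1/2}\le\frac12\Phi^{1/2}+C\mathcal E^{1/2}$. By \eqref{eq:Rbound}, $\Phi\le C(\kappa^2+\eps^2\Phi)$, and a small choice of $\eps$ proves \eqref{eq:boot}.

Now choose $\kappa_0\le\eps$ so small that $C_*\kappa_0^2<\eps^4$, and that $\|M_a(z)-M_a(E)\|_{\mathrm{HS}}^2\le\eps^4$ for all $a$ and $|z-E|\le\kappa_0$. Fix $z\in\CC_+$ with $|z-E|\le\kappa_0$. By Lemma~\ref{lem:apriori} and the resolvent identity, $\Phi$ is continuous in $\lambda$, and $\Phi\le\eps^4$ at $\lambda=0$. By \eqref{eq:boot}, it never takes a value in $(C_*\kappa_0^2,\eps^4]$ as long as $\kappa\le\kappa_0$. Thus $\Phi\le\eps^4$ in this entire range, and \eqref{eq:boot} gives the theorem.
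\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Apply Theorem~\ref{thm:stab} at every point of $I$ and use compactness. We obtain an open interval $I'\supset I$ and constants $\lambda_0,\eta_0,c,C>0$ such that
\[
\EE\|G_\lambda(E+i\eta)\|^2\le C,\qquad \EE\Im\Tr G_\lambda(E+i\eta)\ge c
\]
for $E\in I'$, $0<\eta\le\eta_0$ and $|\lambda|\le\lambda_0$. We conclude as in \cite{Kl}. By Fatou's lemma, $\liminf_{\eta\downarrow0}\int_{I'}\|G_\lambda(E+i\eta)\|^2dE<\infty$ almost surely. The spectral measure at $e$ thus has an $L^2$ density on $I'$. By translation invariance, the same holds at every vertex.

The lower bound shows that each open subinterval of $I'$ meets $\spec H_\lambda$ with positive probability. This event is invariant under the ergodic action of $\GG$, so it has probability one. Applying this to all intervals with rational endpoints gives $I\subset\spec H_\lambda$.
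\end{proof}

\section{Examples}\label{sec:ex}

This section proves Theorem~\ref{thm:main}.

\subsection{Bethe strips}

Let $\GG$ be the free product of $\nu+1$ copies of $\ZZ_2$ and take $L=H_0$, so that $K_0=B$ and $K_a=J=1$. In an eigenbasis of $B$,
\[
M_a=\diag(\mathsf m_i)\quad(a\in S),\qquad M_\circ=\diag\big((\mathsf m_i^{-1}-\mathsf m_i)^{-1}\big),\qquad \mathsf m_i^{-1}=\beta_i-z-\nu\mathsf m_i .
\]
Here $\mathsf m_i$ is the Stieltjes transform of the semicircle law on $[\beta_i-2\sqrt\nu,\beta_i+2\sqrt\nu]$. In the interior of this band, $|\mathsf m_i|=\nu^{-1/2}$ and $\Im\mathsf m_i>0$. Outside the band, $|\mathsf m_i|<\nu^{-1/2}$.

Let $E$ be different from all band edges. Then (\textbf{M1}) holds, and $\|\tT_w\|\le\nu^{-|w|/2}$ gives (\textbf{M3}). The eigenvalues of $\cL$ are $1$, $1+\mathsf m_i\mathsf m_j$ and $1-\nu\mathsf m_i\mathsf m_j$. The last one could vanish only if $E$ lay in both bands. In that case both factors have positive imaginary part, so their product is not a positive number. Thus (\textbf{M2}) holds. Finally, $\rho>0$ inside each band, and Corollary~\ref{cor:ext} proves part (iii).

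\subsection{Energies at which (\textbf{M3}) fails}

From now on $\GG=\FF$ is free of rank at least two. For a representation $X:\FF\to GL_N(\CC)$ put $H_0(X):=\sum_hP_h\otimes X_h$. For $g\in\FF\setminus\{e\}$, let $\cR_g$ be the set of pairs $(E,\zeta)\in\CC\times\CC^*$ such that
\[
\zeta\in\spec X_g\ \Longrightarrow\ E\in\spec H_0(X)\qquad\text{for all representations $X$ of dimension $N\ge2$.}
\]

\begin{lem}\label{lem:guided}
If \textup{(\textbf{M1})} holds at $E$ and \textup{(\textbf{M3})} fails, then $(E,\zeta)\in\cR_g$ for some $|\zeta|=1$ and some $g$ with $1\le|g|\le m|S|$.
\end{lem}

\begin{proof}
\emph{A periodic ray.} Give $\mathcal O_a:=\CC^m/\cC_a$, $a\in S$, the scalar product defined by $Y_a$. The $\tT_b$ induce maps $\mathcal O_a\to\mathcal O_b$. By \eqref{eq:iso}, the map $x\mapsto(\tT_wx)_{|w|=n}$ is an isometry for every $n$.

If for some $n$ all induced maps $\tT_w$ with $|w|=n$ had norm less than one, then (\textbf{M3}) would follow from Lemma~\ref{lem:channels}. By compactness, there are therefore a type $a$, a unit vector $x\in\mathcal O_a$ and an infinite reduced word $\gamma$ with $a\to\gamma$, such that $\tT_wx$ has norm one for every prefix $w$ of $\gamma$. Consequently the space
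\[
\mathcal U_{a,\gamma}:=\{x\in\mathcal O_a:\ \tT_wx=0\text{ whenever $a\to w$ and $w$ is not a prefix of }\gamma\}
\]
is nonzero.

By the isometry property, the spaces $\mathcal U_{a,\gamma}$ are mutually orthogonal in $\bigoplus_a\mathcal O_a$. At most $m|S|$ of them are nonzero. Also, $\tT_{\gamma_1}$ embeds $\mathcal U_{a,\gamma}$ isometrically into $\mathcal U_{\gamma_1,\gamma_2\gamma_3\cdots}$. The shift on this finite set of pairs has a cycle, of length $\ell\le m|S|$, say. The cycle is given by a cyclically reduced word $g=a_1\cdots a_\ell$, and $\tT_g$ is unitary on $\mathcal U_{a_\ell,ggg\cdots}$. Let $x_0$ be a unit eigenvector, with eigenvalue $\zeta$. The vectors $x_i:=\tT_{a_1\cdots a_i}x_0$, $0\le i<\ell$, are orthonormal.

\emph{A non-backtracking eigenvector.} Let $X_gy_0=\zeta y_0$ with $y_0\ne0$, and put $y_i:=X_{a_1\cdots a_i}^{-1}y_0$. On families $\phi=(\phi_a)_{a\in S}$ of vectors in $\CC^m\otimes\CC^N$, consider the operator
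\[
(\mathbf B\phi)_b:=(\tT_b\otimes X_b^{-1})\sum_{a\ne b^{-1}}\phi_a .
\]
It preserves $\bigoplus_a\cC_a\otimes\CC^N$. On the quotient it maps $x_i\otimes y_i$ to $x_{i+1}\otimes y_{i+1}$, and $x_\ell\otimes y_\ell=x_0\otimes y_0$. Thus it fixes the nonzero vector $\sum_{i<\ell}x_i\otimes y_i$. It follows that $\mathbf B\phi=\phi$ for some $\phi\ne0$.

\emph{Back to $H_0$.} The remaining step is an Ihara--Bass computation, in the matrix-valued form used in \cite{BC}. Put $\Psi:=\sum_a\phi_a$ and $\widehat K_b:=K_b\otimes X_b$. The equation $\mathbf B\phi=\phi$ gives
\[
(M_b^*)^{-1}\phi_b=-\widehat K_{b^{-1}}(\Psi-\phi_{b^{-1}}),\qquad \widehat K_b\phi_b=-K_bM_b^*K_b^*(\Psi-\phi_{b^{-1}}).
\]
We compute $\sum_a(M_a^*)^{-1}\phi_a$ in two ways: from the first identity, and from the adjoint of \eqref{eq:DEL} together with the second identity. The result is
\[
-\sum_b\widehat K_b\Psi+\sum_b\widehat K_b\phi_b=(K_0-EJ)\Psi+\sum_b\widehat K_b\phi_b ,
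\]
that is, $(K_0-EJ+\sum_b\widehat K_b)\Psi=0$.

If $\Psi=0$, then $\phi_b=\tT_b\tT_{b^{-1}}\phi_b$ for all $b$. By \eqref{eq:DEL}, $1-\tT_b\tT_{b^{-1}}=M_b^*(M_\circ^*)^{-1}$ is invertible, so this would force $\phi=0$. Hence $\Psi\ne0$. The block $\widehat L$ is invertible in every representation by nilpotency, so the Schur complement formula gives $E\in\spec H_0(X)$.
\end{proof}

We will use Borel's theorem \cite{Bo}: for $g\ne e$ and $N\ge2$, the matrices $X_g$, with $X$ ranging over representations in $SL_N(\CC)$, are Zariski dense in $SL_N(\CC)$. In particular, $\Tr X_g$ is not constant for $N=2$. Since $SL_2(\CC)$ is generated by elementary matrices, there is a polynomial family $X(t):\FF\to SL_2(\CC)$, $t\in\CC$, such that
\begin{equation}\label{eq:family}
X(0)\text{ is trivial}\qquad\text{and}\qquad t\mapsto\Tr X(t)_g\text{ is not constant.}
\end{equation}

\begin{lem}\label{lem:curve}
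The set $\cR_g$ is closed. It is a finite union of points and of irreducible algebraic curves on which $\zeta$ is not constant.
\end{lem}

\begin{proof}
Fix $N\ge2$. The set defined by the implication for this $N$ is constructible, by Chevalley's theorem. We show that it is closed. Let $(E_j,\zeta_j)$ belong to it and converge to $(E,\zeta)$, and let $\zeta\in\spec X_g$. By Borel's theorem, $X'\mapsto\det(X'_g-\zeta)$ does not vanish identically near $X$. Hurwitz's theorem gives representations $X^{(j)}\to X$ with $\zeta_j\in\spec X^{(j)}_g$ for large $j$. Then $E_j\in\spec H_0(X^{(j)})$, and hence $E\in\spec H_0(X)$.

A closed constructible set is Zariski closed, and therefore so is the intersection $\cR_g$ over all $N$. By \eqref{eq:family}, every $\zeta\in\CC^*$ is an eigenvalue of some $X(t)_g$. Thus $\cR_g$ contains only finitely many points with a given $\zeta$.
\end{proof}

\subsection{Free groups}

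Let $\Gamma=\FF$, $q=1$ and $H_0=A$. We claim that every $\cR_g$ is finite. Otherwise $\cR_g$ contains a curve, whose projection to the $\zeta$ coordinate misses only finitely many points. For small $t\ne0$, let $\zeta_t$ be an eigenvalue of $X(t)_g$ in the family \eqref{eq:family}. Then $\zeta_t\ne1$ and $\zeta_t\to1$ as $t\to0$. Hence there are $E_t$ with $(E_t,\zeta_t)\in\cR_g$. Since $E_t\in\spec A(X(t))$, we have $E_t\to|\Lambda|$. By closedness, $(|\Lambda|,1)\in\cR_g$.

Now take a representation $X:\FF\to SO(3)$ that sends two free generators to nontrivial rotations about different axes. Every rotation has the eigenvalue $1$, so $|\Lambda|$ is an eigenvalue of $\sum_{s\in\Lambda}X_s$. A corresponding eigenvector is fixed by each of the unitary matrices $X_s$, and therefore by all of $\FF$. This is impossible, and the claim follows.

By Lemmas~\ref{lem:regular} and~\ref{lem:guided}, the hypotheses of Corollary~\ref{cor:ext} hold on $\spec A$ outside a finite set. This proves part (i).

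\subsection{Virtually free groups}

Let $\FF\subset\Gamma$ have index $q$. A choice of coset representatives identifies $\ell^2(\Gamma)$ with $\ell^2(\FF;\CC^q)$. The operator $A$ takes the form \eqref{eq:H0}, and the potential consists of i.i.d.\ diagonal blocks.

Let $\mu$ be the spectral measure of $A$ at the identity. Its support is $\spec A$, with maximum $E_+:=\|A\|$. On a non-amenable group, the Green function of the simple random walk is finite at its radius of convergence (Guivarc'h; see \cite[Theorem 7.8]{Wo}). This means that $\int(E_+-E)^{-1}\mu(dE)<\infty$, and consequently
\begin{equation}\label{eq:transient}
\mu\big([E_+-\eps,E_+]\big)=o(\eps)\qquad(\eps\downarrow0).
\end{equation}
In particular, $E_+$ is not isolated in the spectrum. By Lemma~\ref{lem:regular}, we have (\textbf{M1}), (\textbf{M2}) and $\rho>0$ on some interval $(E_+-\delta,E_+)$. It remains to show that (\textbf{M3}) holds there after decreasing $\delta$.

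Suppose that (\textbf{M3}) fails along a sequence $E_j\uparrow E_+$. By Lemmas~\ref{lem:guided} and~\ref{lem:curve}, some $\cR_g$ contains an irreducible curve on which neither coordinate is constant, and which passes through a point $(E_+,\zeta_*)$ with $|\zeta_*|=1$. Parametrize a branch of the curve at this point by
\[
\zeta(t)=\zeta_*e^{it^s},\qquad E(t)=E_++ct^l+O(t^{l+1}),\qquad c\ne0,
\]
with positive integers $s$ and $l$.

Choose unitary representations $X^{(N)}$ of dimension $N\to\infty$ such that $N^{-1}\Tr X_h^{(N)}\to0$ for all $h\ne e$ and each $X_g^{(N)}$ has simple spectrum. They exist because independent Haar unitaries have the first property in probability, by Voiculescu's theorem \cite{Vo}, and the second almost surely, by Borel's theorem. The eigenvalues of $X_g^{(N)}$ equidistribute on the unit circle, and the empirical spectral distribution of $H_0(X^{(N)})$ converges to $\mu$.

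The matrices $H_0(X^{(N)})$ are Hermitian. Hence $E(t)$ is real whenever $\zeta(t)$ is an eigenvalue of some $X_g^{(N)}$, and by density whenever $t^s$ is real. Taking $\arg t=0$ and $\arg t=\pi/s$, we see that $s$ divides $l$. For small $t>0$, the function $E(t)$ is therefore strictly monotone and satisfies $|E(t)-E_+|\le Ct^s$.

It follows that distinct eigenvalues $\zeta_*e^{i\alpha}$ of $X_g^{(N)}$ with $0<\alpha<\eps$ produce distinct eigenvalues of $H_0(X^{(N)})$ within distance $C\eps$ of $E_+$. Letting $N\to\infty$ gives
\[
\mu\big([E_+-C\eps,E_+]\big)\ge\frac{\eps}{2\pi q}
\]
for all small $\eps$, which contradicts \eqref{eq:transient}. Corollary~\ref{cor:ext} now proves part (ii) and completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
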